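\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sK}{\mathcal K}
\newcommand{\sL}{\mathcal L}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\I}{\mathsf I}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\CHM}{CHM}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\FT}{FT}
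\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Lefschetz and Tate conjectures]{The Lefschetz standard conjecture and Kahn's form of the Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the standard conjecture of Lefschetz type over $\bar\F_p$ makes every Chow motive in characteristic $p$ finite-dimensional. Under this hypothesis alone, Kahn's sheaf-theoretic conjecture holds in all weights at least equal to the dimension. In each remaining weight it reduces to a statement about cohomology classes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

In \cite{K1}, Kahn gathered several conjectures on algebraic cycles in characteristic $p$ into one. Fix a prime $l\ne p$. For each weight $n$ he defined a morphism
\begin{equation*}\tag{$\mathrm K_n$}
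\Q_l(0)^c\otimes^L\alpha^*\sK_n^M[-n]\to\Q_l(n)^c
\end{equation*}
from Milnor $K$-theory to continuous $l$-adic cohomology, on the \'etale site of smooth $\F_p$-schemes, and he conjectured that it is an isomorphism. His main theorem identifies this conjecture with the following three statements, taken for all $n$ and all smooth projective $X$ over $\F_p$.
\begin{enumerate}
\item The cycle map $CH^n(X)\otimes\Q_l\to H^{2n}(\overline X,\Q_l(n))^{\mathrm{Gal}(\bar\F_p/\F_p)}$ is onto.
\item Frobenius is semi-simple at the eigenvalue $1$ on $H^{2n}(\overline X,\Q_l(n))$.
\item The cycle map is injective.
\end{enumerate}
From the three together he deduced, among others, the conjectures of Parshin and Bass--Tate.

Statement (3) asks for rational equivalences, and the vanishing theorems in $K$-theory depend on it. By work of Kahn \cite{K2} and Jannsen \cite{Ja}, following Soul\'e \cite{So} and Geisser \cite{Ge}, it is a consequence of (1) and (2) for varieties whose motive is finite-dimensional in the sense of Kimura and O'Sullivan. This covers abelian varieties, for which (1) has recently been obtained as well (see \cite{Mi}). For general varieties, Balkan and Schreieder \cite{BS} reduce (1)--(3) to half of the codimensions and translate them into the cohomology of rational function fields, with (3) remaining a hypothesis.

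We obtain the required rational equivalences from Grothendieck's standard conjecture of Lefschetz type:
\begin{itemize}
\item[(B)] For every smooth projective variety over $\bar\F_p$, the inverses of the hard Lefschetz isomorphisms in $l$-adic cohomology are induced by algebraic cycles.
\end{itemize}
This follows from (1) by itself. It also follows from the equality of homological and numerical equivalence, without the Tate conjecture. Our main result is that (B) implies all of the following.
\begin{itemize}
\item Every Chow motive over any field of characteristic $p$ is finite-dimensional (theorem \ref{t:all}).
\item $(\mathrm K_n)$ is an isomorphism on all smooth varieties of dimension $\le n$. In particular the Bass--Tate conjecture holds: $K_n^M(F)$ is torsion for $n>\operatorname{trdeg}(F/\F_p)$ (corollary \ref{c:BT}).
\item For each $X$ and each $n$ separately, (1) and (2) imply (3) and Parshin's conjecture in weight $n$. Hence Kahn's conjecture, up to any given weight and dimension, is equivalent to (1) and (2) in the same range (theorems \ref{t:one} and \ref{t:range}).
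\item In dimension $\le3$, rational and numerical equivalence agree, Parshin's conjecture holds, and Kahn's conjecture is equivalent to the Tate conjecture for divisors on surfaces (corollary \ref{c:three}).
\end{itemize}
As a by-product, (3) can be deleted from Kahn's theorem (corollary \ref{c:equiv}).

Two further steps would be desirable, and we have not been able to take them. We do not prove (B), so the four statements above remain conditional on it. We also do not know whether (1) implies (2), which would make Kahn's conjecture equivalent to the surjectivity of the cycle map.

Here is the idea of the proof. Let $\sE$ be a motive over $\A^1$ with finite-dimensional stalks. We want a symmetric power of its cohomology to vanish. This symmetric power is the cohomology of a motive $\sE^{(d)}$ on $\Sym^d\A^1$. By Lafforgue's theorem, the realisation of $\sE^{(d)}$ occurs in Hecke transforms of sheaves on moduli of vector bundles. After an Artin--Schreier twist, every Hecke transform of large degree has zero cohomology, for an elementary reason which also applies to motives. Conjecture (B) provides the cycles which carry this vanishing over to $\sE^{(d)}$. By induction we get the finite-dimensionality of motives of exponential sums on affine space. We reach projective varieties by degeneration and by Deligne's gcd theorem.

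Section \ref{s1} fixes notation, and section \ref{s2} contains the consequences of (B) that we need. The automorphic input is in section \ref{s3}, which is unconditional. The vanishing theorem is proved in section \ref{s4} and applied to exponential sums in section \ref{s5}. Section \ref{s6} proves finite-dimensionality, and section \ref{s7} returns to Kahn's conjecture.

Several ideas are borrowed. Section \ref{s2} is a version of Andr\'e's deformation principle \cite{An1,An2}. The averaging operators and their spectral analysis come from Frenkel, Gaitsgory and Vilonen \cite{FGV}, and lemma \ref{l:GJ} is a geometric case of the Godement--Jacquet argument. Ayoub \cite{Ay1} proposed using nearby cycles to propagate finiteness from generic hypersurfaces, and Voisin \cite{Vo} used conjectures on homological equivalence to control Chow groups of general complete intersections. The Frobenius trick in proposition \ref{p:affine} is Quillen's \cite{Qu}, and our use of the gcd theorem imitates Katz and Messing \cite{KM}. Once finite-dimensionality is known, section \ref{s7} follows the method of \cite{K1,K2}.

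\section{Relative motives}\label{s1}

\noindent{\bf Notation.} Schemes are quasi-projective over a field of characteristic $p$, and $k$ always denotes an algebraically closed field of characteristic $p$. We fix an embedding $\Q(\zeta_p)\subset\bar\Q_l$ and write $\DM(S)$ for the category of constructible Beilinson motives over $S$ with coefficients in $\Q(\zeta_p)$. For $\pi:X\to\Spec k$ we write $R\Gamma=\pi_*$, $R\Gamma_c=\pi_!$ and $h(X)=\pi_*\one$.

\subsection*{Weights}
We use the six operations on $\DM$, its continuity, its invariance under universal homeomorphisms and the conservativity of geometric stalks \cite{CD1}. The $\bar\Q_l$-adic realisation $\rho$ commutes with the six operations \cite{Ay2,CD2}. We also need the following facts.
\begin{itemize}
\item[(W1)] $\DM(S)$ has a bounded weight structure \cite{He,Bo}. Its heart $\CHM(S)$ consists of the summands of finite sums of objects $f_*\one(i)[2i]$, with $f$ projective with regular source. Over a field these are the Chow motives over its perfect closure. The functors $f^*$ and $f_!$ preserve weights $\le0$, and $f_*$ preserves weights $\ge0$, as does $f^*$ if $f$ is smooth. We call a shift of an object of $\CHM(S)$ \emph{pure}.
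\item[(W2)] Restriction of $\CHM(S)$ to an open subscheme, hence to a generic point, is full and essentially surjective \cite[th.~1.7]{Wi}.
\item[(W3)] For $S$ over $k$, the realisation of a pure motive is a sum of shifts of simple perverse sheaves \cite[6.2.5]{BBD}.
\end{itemize}

A \emph{constituent} of an $l$-adic complex is a simple subquotient of one of its perverse cohomology sheaves.

\begin{lemma}\label{l:supp}
Let $S$ be over $k$, let $A\in\DM(S)$ and let $P$ be a constituent of $\rho(A)$, with support $Z$. Then $P$ is a constituent of $\rho(A')$ for some $A'\in\CHM(S)$ supported on $Z$.
\end{lemma}

\begin{proof}
Since $A$ is an iterated extension of pure motives, we may suppose it pure. By (W3), the stalk of $P$ at the generic point $\eta$ of $Z$ is then a summand of $\rho(A_\eta)$, up to shift. So it occurs in the realisation of a Chow motive over $\eta$. Extend this motive to $Z$ by (W2).
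\end{proof}

\begin{defn}
Let $u$ be an endomorphism of a pure motive $A$ on a $k$-scheme. Write $\rho(A)=C\oplus C'$, with $\rho(u)$ invertible on $C$ and nilpotent on $C'$. We say that $u$ \emph{detects} a simple perverse sheaf $P$ if $P$ is a constituent of $C$.
\end{defn}

A shift of $P$ is then a summand of $C$. Hence, if $\Theta$ is a functor built from the six operations and $\Theta(A)$ is pure, $\Theta(u)$ detects every constituent of $\Theta(P)$.

\subsection*{Finite-dimensional objects}
Let $K$ be a field. An object of $\DM(K)$ is \emph{even} if one of its exterior powers vanishes, \emph{odd} if one of its symmetric powers vanishes, and \emph{finite-dimensional} if it is the sum of an even and an odd object.

\begin{lemma}\label{l:kim}
a) Finite-dimensionality is preserved by sums, summands, shifts, duals, tensor products and tensor functors.\\
b) An endomorphism of a finite-dimensional object is nilpotent if its realisation is. In particular, a finite-dimensional object with zero realisation is zero.\\
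c) Let $A$ be finite-dimensional with $\rho(A)$ in degree $0$. Then $u\in\End(A)$ is invertible if $\rho(u)$ is.
\end{lemma}

\begin{proof}
For a) and b) see \cite{Ki} and \cite[\S9]{AK}. In c), the traces of the powers of $u$ lie in $\Q(\zeta_p)$, hence so do the coefficients of the characteristic polynomial $\chi$ of $\rho(u)$. By b), $\chi(u)$ is nilpotent, and $\chi(0)\neq0$.
\end{proof}

\subsection*{Fourier transform}
A function $g$ on $S$ defines an invertible motive $\sL(g)$, the summand of the Artin--Schreier cover $y^p-y=g$ attached to a fixed nontrivial character of $\F_p$. Tensoring with $\sL(g)$ preserves weights, and $\sL(g+g')\simeq\sL(g)\otimes\sL(g')$. We have $R\Gamma_c(\A^1,\sL(x))=0$, because the cover is again $\A^1$. On $\DM(S\times\A^r)$ put
\[\FT(A)=pr_{2!}(pr_1^*A\otimes\sL(x\cdot y)).\]

\begin{lemma}\label{l:FT}
$\FT$ is an equivalence which preserves weights. It exchanges motives supported on $S\times\{0\}$ with motives pulled back from $S$.
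\end{lemma}

\begin{proof}
The usual proof of Fourier inversion \cite[1.2.2]{Lau} uses only base change, the projection formula and the properties of $\sL$ just recalled. It gives $\FT\circ\FT\simeq(-1)^*(-r)[-2r]$ and the last assertion. By (W1), both $\FT$ and its inverse preserve weights $\le0$. They preserve weights $\ge0$ by orthogonality.
\end{proof}

\section{The fixed part}\label{s2}

Conjecture (B) makes sense over any $k$. It implies that the K\"unneth projectors are algebraic, and that an algebraic endomorphism of $H^i(X)$ has a rational characteristic polynomial. For an ample class $L$, it also gives the algebraicity of the usual operator $\Lambda$, which satisfies $L\Lambda L=L$, and of the lowering operator in the $\mathfrak{sl}_2$-triple of $L$ \cite[\S\S1.4, 2]{Kl1}. In characteristic $p$ it is not known to make homological motives semi-simple. The next lemma is our substitute.

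\begin{lemma}\label{l:sl2}
Assume {\rm(B)} over $k$. Let $f:X\to S$ be a morphism of integral projective $k$-varieties, with $X$ smooth and $\dim S=\delta$. Let $\xi$ be the pull-back of an ample class on $S$. There is an algebraic operator $\theta$ of degree $-2\delta$ on $H^*(X)$ such that $\xi^\delta\theta\xi^\delta$ has the same rank as $\xi^\delta$.
\end{lemma}

\begin{proof}
Choose a decomposition $f_*\bar\Q_l[\dim X]\simeq\bigoplus P_i[-i]$ with the $P_i$ perverse. Then $H^*(X)=\bigoplus H^{i,j}$, where $H^{i,j}=H^j(S,P_i)$ and $|j|\le\delta$. The operator $\xi$ has bidegree $(0,2)$. An ample class on $X$ acts as $L=\sum_{a\ge0}L_a$, with $L_a$ of bidegree $(2-a,a)$. By the hard Lefschetz theorems \cite[6.2.10]{BBD}, $L_0$ and $\xi$ are the raising operators of two commuting $\mathfrak{sl}_2$-actions. The lowering operators $\Lambda_0$ and $\Lambda_\xi$ have bidegrees $(-2,0)$ and $(0,-2)$.

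For an integer $t>0$, let $\Lambda(t)$ be the lowering operator of the ample class $L+t^2\xi$. It is algebraic. Let $\sigma_t$ be multiplication by $t^{-j}$ on $H^{i,j}$. Then
\[\sigma_t(L+t^2\xi)\sigma_t^{-1}=\xi+\sum_a t^{-a}L_a.\]
A lowering operator depends regularly on the raising operator. So $\sigma_t\Lambda(t)\sigma_t^{-1}$ is a rational function of $t$, with value $\Lambda_0+\Lambda_\xi$ at $t=\infty$.

Now $\xi^\delta$ maps $H^{*,-\delta}$ bijectively onto $H^{*,\delta}$ and kills the other summands. Hence $\xi^\delta(\Lambda_0+\Lambda_\xi)^\delta\xi^\delta=\xi^\delta\Lambda_\xi^\delta\xi^\delta$ is a nonzero multiple of $\xi^\delta$. Conjugation by $\sigma_t$ only rescales $\xi$, so $\theta=\Lambda(t)^\delta$ works for almost all $t$.
\end{proof}

\begin{prop}\label{p:fixed}
Assume {\rm(B)} over $k$. Let $K/k$ be finitely generated, with absolute Galois group $\Gamma$, and let $N\in\CHM(K)$. There are $H\in\CHM(k)$ and morphisms $N\to H_K\to N$ whose composition realises the equivariant projection onto $\rho(N)^\Gamma$.
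\end{prop}

\begin{proof}
Let $S$ be a projective model of $K$. By (W1) and (W2) we may suppose that $N$ is the generic stalk of $f_*\one$, with $f:X\to S$ surjective and as in lemma \ref{l:sl2}. Over the smooth locus $S^0$ of $S$, the graph of $f$ is a smooth closed subscheme of $X\times S^0$ of codimension $\delta$. It gives restriction and Gysin morphisms
\[h(X)_K\xrightarrow{r}N\xrightarrow{g}h(X)_K(\delta)[2\delta].\]
On cohomology, $gr$ is the product with the class of a fibre, which is a nonzero multiple of $\xi^\delta$.

By (W3), $\rho(N)$ is a semi-simple $\Gamma$-module, and $r$ has image $\rho(N)^\Gamma\simeq H^{*,-\delta}$. The dimension of this space is the rank of $\xi^\delta$. So $g$ is injective on it, and $e=r\theta g$ induces an automorphism of it by lemma \ref{l:sl2}. Being equivariant, $g$ kills the other isotypic components. The eigenvalues of $e$ on $\rho(N)^\Gamma$ are eigenvalues of $\theta gr$, hence algebraic numbers. Therefore some rational polynomial in $e$ without constant term realises the projection, and it factors through $H=h(X)$.
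\end{proof}

\begin{cor}\label{c:B}
{\rm(B)} over $\bar\F_p$ implies {\rm(B)} over every $k$.
\end{cor}

\begin{proof}
The last proof also works with rational coefficients. Spread a polarised variety out to a smooth projective family $X\to S$ over $\bar\F_p$, with $S$ smooth and connected. The operators $\Lambda$ of the fibres form a section of $\rho(N)$, where $N$ is a Tate twist of the relative motive of $X\times_SX$. After shrinking $S$, proposition \ref{p:fixed} gives morphisms $N\to H_S\to N$ whose composition fixes this section. At a closed point $s$, (B) provides $\one\to N_s\to H$. The resulting morphism $\one_S\to H_S\to N$ realises $\Lambda$ at $s$, hence everywhere.
\end{proof}

\begin{prop}\label{p:transfer}
Assume {\rm(B)}. Let $S$ be over $k$ and let $P$ be a simple perverse sheaf on $S$, whose support $Z$ has generic point $\eta$. Let $A,G\in\CHM(S)$ be supported on $Z$ in a neighbourhood of $\eta$, and let $u\in\End(A)$ detect $P$. Then there are $H\in\CHM(k)$ and $v\in\End(G)$ such that
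\begin{itemize}
\item[(i)] $v$ factors through $u\otimes1:A\otimes H\to A\otimes H$;
\item[(ii)] $v$ acts by a scalar on each isotypic component of the Galois module $\rho(G_\eta)$, and by a nonzero scalar on the component of type $P$.
\end{itemize}
\end{prop}

\begin{proof}
By (W2) it suffices to construct the morphisms over $\eta$. Let $\Gamma$ be its Galois group. For a simple $\Gamma$-module $V$, let $W_V$ be the graded space $\Hom_\Gamma(V,\rho(A_\eta))$. The K\"unneth projectors of $A_\eta$ are algebraic over $\bar\eta$ by corollary \ref{c:B}, hence over $\eta$ by a transfer argument. Since $u$ is not nilpotent on $W_P$, there are a lift $\pi$ of a K\"unneth projector and an integer $j\ge1$ such that $u'=\pi u^j$ has nonzero supertrace on $W_P$.

Proposition \ref{p:fixed} gives morphisms $A^\vee\otimes G\to H\to A^\vee\otimes G$ over $\eta$. By adjunction they define $a:G\to A\otimes H$ and $b:A\otimes H\to G$. Put $v=b(u'\otimes1)a$. The projection of $V^\vee\otimes V$ onto its invariants has partial trace $(\dim V)^{-1}1_V$. Hence $v$ acts on the component of type $V$ by the supertrace of $u'$ on $W_V$, divided by $\dim V$.
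\end{proof}

\section{Hecke operators}\label{s3}

\noindent{\bf Notation.} Put $\A^{(d)}=\Sym^d\A^1$. For a sheaf or a motive $E$ on $\A^1$, let $E^{(d)}$ be the $\mathfrak S_d$-invariant part of the direct image of $E^{\boxtimes d}$ on $\A^{(d)}$. If $E$ is an irreducible lisse sheaf on $\A^1_k$, then $E^{(d)}[d]$ is a simple perverse sheaf with full support.

Given $n,m\ge1$, let $\Bun$ be the stack of rank $n$ bundles on $\PP^1$ trivialised along the divisor $m\infty$. A \emph{modification} of length $d$ is a map $\varphi:M\to M'$ respecting the trivialisations, with $\deg M'-\deg M=d$. The divisor of $\det\varphi$ lies in $\A^{(d)}$. For $T\to\Bun$, let $\Mod^d(T)$ be the scheme of pairs $(t,M_t\subset M')$ with $M'$ a modification of length $d$. The map
\[f:\Mod^d(T)\to\A^{(d)}\times T\]
is projective. If $T\to\Bun$ is smooth, so is the map $\Mod^d(T)\to\Bun$ given by $M'$, because torsion quotients of a bundle on a curve are unobstructed.

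\subsection*{Functions}
Let $E$ be a lisse sheaf of rank $n$ on $\A^1_{\F_q}$. Laumon's sheaf for $E^\vee$ lives on the stack of torsion sheaves of length $e$ on $\A^1$. It is the $\mathfrak S_e$-invariant summand of the direct image of $(E^\vee)^{\boxtimes e}$ from the stack of complete flags of torsion sheaves (see \cite[\S2]{FGV}; we omit shifts and twists). Given two families $M,M''$ in $\Bun$, pull it back by the cokernel map to the scheme of modifications $M\to M''$ of length $e$. Let $\sK_e(M,M'')$ be its direct image with proper supports on the parameter space. This construction commutes with base change, and $E$ may vary in a family.

The trace function of $\sK_e$ is the kernel of a Hecke operator $A_e$ on functions on $\Bun(\F_q)$. For $D\in\A^{(d)}(\F_q)$, let $(T_D\phi)(M)$ be the sum of the $\phi(M')$ over the modifications $M\subset M'$ with divisor $D$.

\begin{lemma}\label{l:hecke}
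Suppose that $E$ is geometrically irreducible, that $m\ge n+\Sw_\infty(E)$ and that $e>2n^2m$. Then\\
a) $T_DA_e=q^{-d}\tr(\mathrm{Frob},E^{(d)}_D)\,A_{e+d}$;\\
b) $A_e$ acts by a nonzero scalar on some nonzero cusp form having a central character.
\end{lemma}

\begin{proof}
Identify $\bar\Q_l$ with $\mathbb C$. By the spectral decomposition \cite{MW}, it suffices to check a) on each automorphic representation $\Pi$ of $GL_n$ with a vector of level $m\infty$. Lafforgue's correspondence \cite[VI.9, VII.5]{Laf}, applied to the cuspidal support of $\Pi$, gives a semi-simple lisse Weil sheaf $\sigma$ of rank $n$ on $\A^1$. We normalise $\sigma$ so that $T_D$ acts by $\tr(\mathrm{Frob},\sigma_D^{(d)})$. By the local computation in \cite[\S10]{FGV}, $A_e$ then acts by the coefficient $c_e$ of $t^e$ in $L(\A^1,E^\vee\otimes\sigma,t)$.

The supercuspidal support of $\Pi_\infty$ has depth $\le m-1$. A supercuspidal representation of $GL_r$ of this depth has conductor $\le rm$ \cite{LR}, so $\Sw_\infty(\sigma)\le nm$. The Euler--Poincar\'e formula gives
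\[\dim H^1_c(\A^1_{\bar\F_q},E^\vee\otimes\sigma)\le n(\Sw_\infty E+\Sw_\infty\sigma)\le2n^2m.\]

If $\sigma$ is not geometrically isomorphic to $E$, then $H^2_c$ vanishes, so $c_e=c_{e+d}=0$. Otherwise $\sigma=E\otimes z^{\deg}$ for a constant $z$, and the $L$-function is $R(zt)/(1-qzt)$, where
\[R(t)=\det(1-t\,\mathrm{Frob}\mid H^1_c(E^\vee\otimes E)).\]
Then $c_e=R(1/q)(qz)^e$, which gives a).

The sheaf $E^\vee\otimes E$ is pure of weight $0$ \cite[VII.6]{Laf}, so its $H^1_c$ has weights $\le1$ and $R(1/q)\ne0$. The cuspidal representation attached to $E$ has conductor $\le m$ at $\infty$, hence a vector of level $m\infty$ \cite{JPS}. This gives b).
\end{proof}

\subsection*{Sheaves}
By a \emph{geometric complex} $\sF$ on $\Bun_k$ we mean a complex $\sF_Y$ on each $k$-scheme $Y\to\Bun$, compatible with pull-back up to isomorphism, such that each $\sF_Y$ is a summand of the realisation of a motive.

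\begin{prop}\label{p:hecke}
Let $\sE$ be a pure motive on $\A^1_k$ such that $\rho(\sE)$ is a lisse sheaf, and let $E$ be an irreducible summand of rank $n$. There is an $m$ with the following property. For every $d\ge1$ there are, after an extension of $k$, a geometric complex $\sF$, a connected affine scheme $T_0$ smooth over $\Bun$ and a simple perverse sheaf $P_0$ on $T_0$, such that $E^{(d)}[d]\boxtimes P_0$ is a constituent of $f_!\sF_Q$, where $Q=\Mod^d(T_0)$.
\end{prop}

\begin{proof}
1) \emph{Spreading out.} There is a smooth integral $\F_p$-scheme $B$, with function field contained in $k$, such that $\rho(\sE)$ extends to a lisse sheaf on $\A^1\times B$. The zero section makes $\pi_1(\A^1\times B)$ the semi-direct product of $\pi_1(B)$ and the image of $\pi_1(\A^1_k)$. An open subgroup of $\pi_1(B)$ fixes the class of $E$ and so acts on it projectively. On a smaller open subgroup this action lifts to $SL_n$.

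So, after a finite \'etale base change, $E$ extends to $\A^1\times B$. Shrinking $B$, we may suppose that all its fibres are geometrically irreducible with the same Swan conductor $s$. Put $m=n+s$ and fix $e>2n^2m$.

2) \emph{Choice of a second bundle.} A cusp form of level $m\infty$ vanishes at $M=M_1\oplus M_2$ if $M_1,M_2\ne0$ and $\operatorname{Ext}^1(M_2,M_1(-m\infty))=0$, since its value there is a constant term. So the bundles of degree in $[0,n)$ which can lie in its support belong to a bounded family, independent of $q$. The same holds for their modifications of length $e+d$. Choose affine $\F_p$-schemes $T_0$ and $T_2$, smooth over $\Bun$, whose $\F_q$-points cover these two families for all $q$.

By lemma \ref{l:hecke} b), the trace function of $\sK_{e+d}$ on $T_0\times T_2\times B$ is nonzero at some point above each closed point of $B$. Project all points where it is nonzero to $T_2\times B$. Replace $B$ by an irreducible component of the closure of the image which dominates $B$, and extend $k$ accordingly. We now have a family $M''$ over $B$ such that the trace function of $\sK_{e+d}(-,M'')$ on $T_0\times B$ does not vanish identically above any dense open subset of $B$. Hence the class of this complex in the Grothendieck group involves a simple perverse sheaf $P$ whose support dominates $B$. Replace $T_0$ by the connected component which carries $P$.

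3) \emph{Conclusion.} Put $\sF=\sK_e(-,M'')$. By lemma \ref{l:hecke} a), the complexes
\[f_!\sF_Q\qquad\text{and}\qquad E^{(d)}(d)\boxtimes_B\sK_{e+d}(-,M'')\]
on $\A^{(d)}\times T_0\times B$ have the same trace function over every finite field. So they have the same class in the Grothendieck group \cite[1.1.2]{Lau}. As the fibres of $E$ are geometrically irreducible, the functor $E^{(d)}[d]\boxtimes_B-$ takes distinct simple perverse sheaves to distinct simple perverse sheaves. Therefore $E^{(d)}[d]\boxtimes_BP$ is a constituent of $f_!\sF_Q$.

Pull back along $\Spec k\to B$. This is exact for the perverse $t$-structure up to a shift, and it does not kill $P$. Take for $P_0$ a constituent of $P_k$. Finally, $\sF$ is geometric over $k$ by construction, since $E^\vee$ is a summand of the realisation of a motive.
\end{proof}

\section{A vanishing theorem}\label{s4}

Let $U^{(d)}\subset\A^{(d)}$ be the open set of divisors not containing $0$. Let $\tau$ be the function on it which sends the divisor with points $x_1,\dots,x_d$ to $\sum 1/x_i$. For any $S$, define
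\[\I:\DM(\A^{(d)}\times S)\to\DM(S),\qquad \I(A)=pr_!\bigl(A_{|U^{(d)}\times S}\otimes\sL(\tau)\bigr).\]

\begin{thm}\label{t:van}
Assume {\rm(B)}. Let $\sE$ be a pure motive on $\A^1_k$ whose geometric stalks are finite-dimensional and whose realisation is a lisse sheaf in degree $0$. Then $\I(\sE)$ is odd.
\end{thm}

The proof needs two lemmas.

\begin{lemma}\label{l:GJ}
Let $M,M'\in\Bun(k)$ with $\deg M'-\deg M\ge n(m+1)$. Let $Y$ be the variety of modifications $\varphi:M\to M'$ which are invertible at $0$. Then $R\Gamma_c(Y,\sL(\tau))=0$ in $\DM(k)$.
\end{lemma}

\begin{proof}
Write $M=\bigoplus\sO(a_j)$ and $M'=\bigoplus\sO(b_j)$, with both sequences non-increasing. Then $\varphi$ is a matrix of polynomials $\varphi_{jj'}(x)$ of degree $\le b_j-a_{j'}$, whose top $m$ coefficients are prescribed, and
\[\tau=-\tr\bigl(\varphi(0)^{-1}\varphi'(0)\bigr).\]
The nonempty geometric fibres of $\varphi\mapsto\varphi(0)$ are affine spaces on which $\tau$ is affine-linear. It suffices to show that $\tau$ is not constant on any of them.

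There is an $i$ with $b_i-a_i\ge m+1$. For $j\le i\le j'$ we may add $cx$ to $\varphi_{jj'}$ without leaving the fibre. This changes $\tau$ by $-c\,(\varphi(0)^{-1})_{j'j}$. These entries of $\varphi(0)^{-1}$ form a block with $n-i+1$ rows and $i$ columns, and such a block of an invertible $n\times n$ matrix is nonzero.
\end{proof}

\begin{lemma}\label{l:kill}
Assume {\rm(B)}. Let $E$ and $m$ be as in proposition \ref{p:hecke}, and put $d=n(m+1)$. After an extension of $k$, there are $A\in\CHM(\A^{(d)})$ and $u\in\End(A)$ such that $u$ detects $E^{(d)}[d]$ and $\I(u)=0$.
\end{lemma}

\begin{proof}
Take $\sF,T_0,P_0$ and $Q$ from proposition \ref{p:hecke}.

1) \emph{A second chart.} Choose $a$ such that $M'(a)$ is globally generated for all $M'$ parametrised by $Q$. Let $j:\tilde Q\to Q$ be a torsor under a vector bundle with $\tilde Q$ affine (Jouanolou's device). On $\tilde Q$, the bundle with fibres $H^0(M'(a))$ is generated by $r$ sections, for some $r$.

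Let $T$ classify the $M'\in\Bun$ of the same degree with $M'(a)$ globally generated, together with $r$ sections spanning $H^0(M'(a))$. This is a quasi-projective scheme, smooth over $\Bun$. Put $R=Q\times_{\Bun}T$. The projections $\pi_Q$ and $\pi_T$ are smooth, $\pi_Q$ has nonempty geometrically connected fibres, and $j$ lifts to a map $\sigma:\tilde Q\to R$.

The fibres of $R\to T_0\times T$ are the varieties of modifications $M\to M'$. Lemma \ref{l:GJ}, base change and the projection formula give
\begin{equation}\label{e:zero}
\I(f_!\pi_{Q!}\pi_T^*C)=0\qquad\text{for every }C\in\DM(T).
\end{equation}

2) \emph{Motives on the two charts.} There is a constituent $P_Q$ of $\sF_Q$ such that $E^{(d)}[d]\boxtimes P_0$ is a constituent of $f_!P_Q$. Up to shift, $P_R=\pi_Q^*P_Q$ is a simple perverse sheaf. Since $\pi_Q^*\sF_Q\simeq\pi_T^*\sF_T$, it is a constituent of $\pi_T^*P_T$ for some constituent $P_T$ of $\sF_T$. As $\pi_T$ is smooth, the support of $P_R$ is an irreducible component of that of $\pi_T^*P_T$.

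Let $A_Q\in\CHM(Q)$ and $A_T\in\CHM(T)$ be given by lemma \ref{l:supp} for $P_Q$ and $P_T$. Apply proposition \ref{p:transfer} to $P_R$ and to the identity of $\pi_T^*A_T$. We obtain an endomorphism
\[v:\pi_Q^!A_Q\to\pi_T^*A_T\otimes H\to\pi_Q^!A_Q\]
which detects $P_R$.

3) \emph{Descent to $Q$.} By homotopy invariance, $j_!\sigma^!\pi_Q^!=j_!j^!$ is the identity functor. So $w=j_!\sigma^!(v)$ is an endomorphism of $A_Q$, and it detects $P_Q$. The counits give morphisms
\[A_Q=\pi_{Q!}\sigma_!\sigma^!\pi_Q^!A_Q\xrightarrow{s}\pi_{Q!}\pi_Q^!A_Q\xrightarrow{\varepsilon}A_Q\]
with $\varepsilon s=1$ and $sw=\pi_{Q!}(v)s$. Hence $w=\varepsilon\,\pi_{Q!}(v)\,s$ factors through $\pi_{Q!}\pi_T^*(A_T\otimes H)$, and $\I(f_!w)=0$ by \eqref{e:zero}. Since $f$ is projective, $f_!A_Q$ lies in $\CHM(\A^{(d)}\times T_0)$, and $f_!w$ detects $E^{(d)}[d]\boxtimes P_0$.

4) \emph{Elimination of $T_0$.} Choose a map from $T_0$ to an affine space which is finite and surjective on the support of $P_0$. Let $\Theta$ be the following composition of functors, acting in the variable $T_0$. Restrict to the geometric generic fibre of this map, push forward along a closed embedding of that fibre in an affine space, apply $\FT$, and restrict to the geometric generic point $\Spec k'$ of the dual space.

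The two restrictions are composed of pro-\'etale maps and universal homeomorphisms, so $\Theta$ preserves weights by (W1) and lemma \ref{l:FT}. It commutes with $\I$ by base change. The first step turns $P_0$ into a nonzero complex with finite support, so $\Theta(P_0)\ne0$. Thus $A=\Theta(f_!A_Q)$ and $u=\Theta(f_!w)$ have the required properties over $k'$.
\end{proof}

\begin{proof}[Proof of theorem \ref{t:van}]
We may extend $k$. Write $\rho(\sE)=E_1\oplus\dots\oplus E_s$ with the $E_i$ irreducible. Let $d_i$ and $u_i$ be given by lemma \ref{l:kill}, and take $N\ge d_1+\dots+d_s$. The motive $\sE^{(N)}$ is pure. Its realisation is the sum, over $N_1+\dots+N_s=N$, of the direct images of the sheaves $\boxtimes_iE_i^{(N_i)}$ under addition of divisors. All its constituents therefore have full support.

In each term some $N_i$ is at least $d_i$. So each constituent $P$ is, for some $i$, a constituent of
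\[\mathrm{add}_*\bigl(E_i^{(d_i)}\boxtimes\rho(\sE)^{(N-d_i)}\bigr).\]
It is then detected by $\mathrm{add}_*(u_i\boxtimes1)$. This endomorphism is killed by $\I$, by the K\"unneth formula and the additivity of $\tau$. After shifting to weight $0$, proposition \ref{p:transfer} gives $v_P\in\End(\sE^{(N)})$ with $\I(v_P)=0$. It acts by scalars on the isotypic components of the realisation, and by a nonzero scalar on that of $P$.

A general rational linear combination $v$ of the $v_P$ has invertible realisation. The geometric stalks of $\sE^{(N)}$ are summands of tensor products of stalks of $\sE$, so they are finite-dimensional. By lemma \ref{l:kim} c), $v$ is invertible on every stalk, hence invertible. Since $\I(v)=0$, we get
\[\Sym^N\I(\sE)=\I(\sE^{(N)})=0.\qedhere\]
\end{proof}

\section{Exponential sums}\label{s5}

\begin{defn}
Let $g$ be a function on a smooth equidimensional $k$-variety $V$. The pair $(V,g)$ is \emph{good} if the canonical morphism
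\[c(V,g):R\Gamma_c(V,\sL(g))\to R\Gamma(V,\sL(g))\]
factors through a finite-dimensional object of $\DM(k)$.
\end{defn}

\begin{lemma}\label{l:spec}
Let $\pi:\mathcal V\to\A^1_k$ be smooth of relative dimension $d$, and let $g$ be a function on $\mathcal V$. If the geometric generic fibre of $(\mathcal V,g)$ is good, so is the fibre at $0$.
\end{lemma}

\begin{proof}
Put $A=\pi_!\sL(g)$ and $A'=\pi_!\sL(-g)(d)[2d]$. Cup-product and the trace give a pairing $A\otimes A'\to\one$. On each fibre, Poincar\'e duality identifies the adjoint map $A\to A'^\vee$ with $c$. Replacing $\A^1$ by a smooth curve finite over it, we may suppose that $A_\eta\to A_\eta'^\vee$ factors through a finite-dimensional object $C$ over the generic point $\eta$.

At a point $x$ above $0$, Ayoub's total nearby cycles give a tensor functor $\Psi:\DM(\eta)\to\DM(k)$. It comes with natural maps $A_x\to\Psi(A_\eta)$ compatible with tensor products \cite[\S10]{Ay2}. So $c$ on the fibre at $x$ is the composition
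\[A_x\to\Psi(A_\eta)\to\Psi(A'_\eta)^\vee\to A_x'^\vee,\]
and the middle arrow factors through $\Psi(C)$.
\end{proof}

Let $S$ be $\Spec k$ or $\A^1_k$. A function on $\A^r\times S$ is \emph{of Fermat type} if it is $\sum c_ix_i^D$ plus terms of lower degree in $x$, with $c_i\in k^*$, $D\ge2$ and $p\nmid D$.

\begin{lemma}\label{l:clean}
Let $g$ be of Fermat type and let $\pi:\A^r\times S\to S$ be the projection. Then $\pi_!\sL(g)\to\pi_*\sL(g)$ is an isomorphism. This motive is pure, and its realisation is a lisse sheaf of rank $(D-1)^r$ in degree $r$.
\end{lemma}

\begin{proof}
The statement on the realisation is Deligne's \cite[\S3.7]{De}. Purity follows from the first assertion and (W1).

For the first assertion we show that $j_!\sL(g)=j_*\sL(g)$, where $j$ is the inclusion in $\PP^r\times S$. Pull back to $(\A^{r+1}-0)\times S$, where $g=G/x_0^D$ with $G$ homogeneous. The map $(G,x_0)$ to $\A^2$ is smooth along $x_0=0$. By smooth base change we are reduced to $\sL(u/y^D)$ on the open set $y\ne0$ of $\A^2$.

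Let $C$ be the restriction of $j_*\sL(u/y^D)$ to $y=0$. The action $(u,y)\mapsto(u+ty^D,y)$ of $\mathbb G_a$ fixes this line pointwise and adds $t$ to $u/y^D$. Smooth base change gives $\one\boxtimes C\simeq\sL(t)\boxtimes C$. Taking the direct image with proper supports along $\mathbb G_a$, we find $C=0$.
\end{proof}

\begin{prop}\label{p:exp}
Assume {\rm(B)}. Then $(\A^r,g)$ is good for every polynomial $g$.
\end{prop}

\begin{proof}
Any $g$ is the fibre at $t=0$ of $g+t\sum x_i^D$, with $D>\deg g$. By lemma \ref{l:spec} it suffices to treat polynomials of Fermat type. For these, goodness means that $R\Gamma_c(\A^r,\sL(g))$ is finite-dimensional, by lemma \ref{l:clean}. We argue by induction on $r$, for all $k$ at once. The case $r=0$ is trivial.

Let $\pi$ be the first projection. By lemma \ref{l:clean} and the induction hypothesis, $\sE=\pi_!\sL(g)[r-1]$ satisfies the assumptions of theorem \ref{t:van}. Apply that theorem over $\overline{k(t)}$, in the coordinate $x_1-1/t$. It shows that the family
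\[\mathcal V=\{tx_1\ne1\}\subset\A^r\times\A^1,\qquad g+\frac t{tx_1-1}\]
has good geometric generic fibre. Its fibre at $t=0$ is $(\A^r,g)$, and lemma \ref{l:spec} applies.
\end{proof}

Below, $F$ denotes the absolute Frobenius.

\begin{prop}\label{p:affine}
Assume {\rm(B)}. Let $V$ be a smooth connected affine $k$-variety whose tangent bundle satisfies $[T_V]\in\Z+(F^*-1)K_0(V)$. Then $(V,0)$ is good.
\end{prop}

\begin{proof}
Embed $V$ in $\A^r$, with normal bundle $N$. The deformation to the normal cone is an affine scheme, smooth over $\A^1$, with generic fibre $\A^r$ and special fibre the total space of $N$. Every function $g$ on $N$ extends to it. So $(N,g)$ is good by proposition \ref{p:exp} and lemma \ref{l:spec}.

As $V$ is affine, there are vector bundles $W,W'$ such that $[N]\equiv[W]-[F^*W]$ modulo $\Z$ and $F^*W\oplus W'$ is trivial. After increasing $r$ and adding a trivial bundle to $W'$, we have $N\simeq W\oplus W'$. The relative Frobenius $W\to F^*W$ then gives a universal homeomorphism $N\to V\times\A^s$. Hence $(V\times\A^s,g)$ is good for every $g$.

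Take $g=\sum z_i^{p+1}$, where the $z_i$ are the coordinates of $\A^s$. By lemma \ref{l:clean} and the K\"unneth formula, $c(V\times\A^s,g)=c(V,0)\otimes1_G$ with $G=R\Gamma_c(\A^s,\sL(g))$. The object $G$ is finite-dimensional, with Euler characteristic $(-p)^s$. If $c(V,0)\otimes1_G$ factors through $C$, its partial trace $(-p)^sc(V,0)$ factors through $C\otimes G^\vee$.
\end{proof}

\section{Finite-dimensionality}\label{s6}

\subsection*{Varieties over $\bar\F_p$}

\begin{lemma}\label{l:cover}
Every smooth connected projective $k$-variety $X$ is dominated by another one, $X'$, such that $[T_{X'}]\in\Z+(F^*-1)K_0(X')$.
\end{lemma}

\begin{proof}
Replacing $X$ by the flag bundle of $T_X$, we may suppose that $[T_X]$ is a sum of classes of line bundles. Let $d=\dim X$ and $\nu=\prod_{j=1}^d(p^j-1)$. On any smooth connected variety of dimension $d$, $F^*$ acts by $p^j$ on the $j$-th graded piece of the codimension filtration of $K_0$. Hence $\nu\tilde K_0\subset(F^*-1)K_0$, where $\tilde K_0$ is the ideal of classes of rank $0$.

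We use a Bloch--Gieseker cover \cite{BG}. Choose very ample bundles $L_1,\dots,L_s$ generating a group which contains the line bundles above. Choose $a\ge d$ with $\nu\mid a+1$, and $a+1$ general sections of each $L_i$. Their divisors together have normal crossings, and they define a map $X\to(\PP^a)^s$. Let $\mu$ be a large power of $\nu$. Let $X'$ be a connected component of the pull-back to $X$ of the endomorphism of $(\PP^a)^s$ which raises all coordinates to the power $\mu$.

Since $p\nmid\mu$, $X'$ is smooth. On it we have $L_i=L_i'^{\mu}$ for line bundles $L'_i$, and
\[[T_{X'}]=[T_X]+(a+1)\sum_i([L_i']-[L_i]).\]
Moreover $[T_X]-d$ becomes a sum of classes $[L]^\mu-1=\sum_{j=1}^d\binom\mu j([L]-1)^j$, and these binomial coefficients are divisible by $\nu$. So $[T_{X'}]-d\in\nu\tilde K_0(X')$.
\end{proof}

Let $X$ be smooth, projective and geometrically connected of dimension $d\ge2$ over $\F_q$, and let $\sO(1)$ be the square of a very ample bundle. For a smooth $Y\in|\sO(1)|$ defined over $\F_{q^r}$, let $\chi_Y\in\Q[T]$ be the characteristic polynomial of the $q^r$-Frobenius on the cokernel of $H^*(\overline X)\to H^*(\overline Y)$. This cokernel lies in degree $d-1$.

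\begin{lemma}\label{l:gcd}
After a finite extension of $\F_q$, for every $\beta\in\bar\Q$ there are $r$ and $Y$ such that $\chi_Y(\beta^r)\ne0$.
\end{lemma}

\begin{proof}
Take a sufficiently general Lefschetz pencil $(Y_t)$, and extend $\F_q$ so that it is defined there. Deligne's gcd theorem \cite[\S4.5]{De} (see also \cite{KM}) says the following. If $\prod_i(1-\beta_i^rT)$ divides $\det(1-T\,\mathrm{Frob}\mid H^{d-1}(\overline Y_t))$ for all $r$ and all $t\in\F_{q^r}$ with $Y_t$ smooth, then $\prod_i(1-\beta_iT)$ divides $R(T)=\det(1-T\,\mathrm{Frob}\mid H^{d-1}(\overline X))$. If the lemma failed for some $\beta$, necessarily nonzero, this would apply to $(1-\beta T)R(T)$, which is absurd.
\end{proof}

\begin{thm}\label{t:Fp}
Assume {\rm(B)}. Then every Chow motive over $\bar\F_p$ is finite-dimensional.
\end{thm}

\begin{proof}
By lemma \ref{l:cover} it suffices to treat $h(X)$, where $X$ is connected, $\sO(1)$ is as above and
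\[[T_X]\in\Z+\Z[\sO(1)]+(F^*-1)K_0(X).\]
This condition passes to smooth members $Y$ of $|\sO(1)|$. Motives of curves are finite-dimensional \cite{Ki}. By induction we may therefore suppose that $d=\dim X\ge2$ and that all the $h(Y)$ are finite-dimensional.

Let $J\subset\End h(X)$ be the two-sided ideal of endomorphisms which factor through a finite-dimensional object of $\DM(\bar\F_p)$. By lemma \ref{l:kim} a), it is enough to show that $1\in J$. Choose a model of $X$ over a field $\F_q$ as in lemma \ref{l:gcd}, and let $\phi\in\End h(X)$ be its Frobenius.

Let $i:Y\to X$ be defined over $\F_{q^r}$, with Frobenius $\phi_Y$, so that
\[i^*\phi^r=\phi_Yi^*,\qquad\phi^ri_*=q^ri_*\phi_Y.\]
On cohomology, $L=i_*i^*$ has the same kernel as $i^*$, by the Lefschetz theorems. Hence $1-i^*\Lambda i_*$ kills the image of $i^*$. On the other hand, $\chi_Y(\phi_Y)$ maps $H^*(Y)$ into this image. So
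\[w=\chi_Y(\phi_Y)(1-i^*\Lambda i_*)\in\End h(Y)\]
has nilpotent realisation, and $w^N=0$ for some $N$ by lemma \ref{l:kim} b). Put
\[a=\bigl(\chi_Y(\phi^r)(1-\Lambda L)\bigr)^N,\qquad b=\bigl(\chi_Y(q^{-r}\phi^r)(1-L\Lambda)\bigr)^N.\]
Then $i^*a=w^Ni^*=0$ and $bi_*=i_*w^N=0$.

Let $V=X-Y$. By the localisation triangles, $a$ factors through $R\Gamma_c(V,\one)\to h(X)$ and $b$ factors through $h(X)\to R\Gamma(V,\one)$. Thus $ba$ factors through $c(V,0)$. As $V$ is affine and $\sO(1)$ is trivial on it, proposition \ref{p:affine} gives $ba\in J$. Also $\Lambda L$ and $L\Lambda$ lie in $J$, since they factor through twists of $h(Y)$. Therefore
\[\bigl(\chi_Y(\phi^r)\,\chi_Y(q^{-r}\phi^r)\bigr)^N\in J.\]

It remains to see that, as $Y$ varies, the polynomials $\chi_Y(T^r)\chi_Y(q^{-r}T^r)$ have no common root. The roots of the first factor have weight $d-1$, and those of the second have weight $d+1$. A common root would therefore be a root of all the first factors or of all the second factors. Lemma \ref{l:gcd} excludes both.
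\end{proof}

\subsection*{Other fields}

\begin{thm}\label{t:all}
Assume {\rm(B)}. Then every Chow motive with rational coefficients over a field of characteristic $p$ is finite-dimensional.
\end{thm}

\begin{proof}
By corollary \ref{c:B} and transfers, the K\"unneth projectors are algebraic over every such field. So finite-dimensionality is equivalent to the nilpotence of all homologically trivial endomorphisms. Indeed, given nilpotence, the even K\"unneth projector lifts to an idempotent, and an exterior or symmetric power with zero realisation is zero. Nilpotence can be tested after extending the ground field and the coefficients. By theorem \ref{t:Fp} and induction on the transcendence degree, it suffices to pass from $k$ to a finite extension $K$ of $k(t)$.

Let $u$ be a homologically trivial endomorphism of $M\in\CHM(K)$. Let $N$ be the direct image of $M^\vee\otimes M$ on $\Spec k(t)$, so that $\Hom(\one,N)=\End(M)$. By (W2), extend $N$ to $\sN\in\CHM(\PP^1_k)$, and extend $1\otimes u$ to $w\in\End(\sN)$. On perverse cohomology, $w$ kills the constituents with full support.

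Suppose that $\rho(\sN)$ has a constituent supported at a point $x$, and choose an affine coordinate vanishing at $x$. Apply proposition \ref{p:fixed} and (W2) to $\FT(\sN_{|\A^1})$, and transform back by lemma \ref{l:FT}. We obtain an endomorphism $e_x$ of $\sN_{|\A^1}$ which factors through a motive supported at $x$, and so extends to $\sN$. It is the identity on the part of the perverse cohomology supported at $x$.

Then $w'=w\prod_x(1-e_x)$ agrees with $w$ at the generic point and vanishes on perverse cohomology. So $\rho(w')$ is nilpotent. By the result over $k$, $w'$ is nilpotent on the Chow motive $R\Gamma(\PP^1,\sN)$, hence on $\Hom(\one,\sN)$. By (W2) this group surjects onto $\End(M)$, where $w'$ acts as composition with $u$. So $u$ is nilpotent.
\end{proof}

\section{Back to Kahn's conjecture}\label{s7}

In this section motives have rational coefficients. As in \cite{K1}, $\mathcal S_d$ is the \'etale site of smooth $\F_p$-varieties of dimension $\le d$.

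\begin{thm}\label{t:one}
Assume {\rm(B)}. Let $X$ be smooth and projective over $\F_p$, and suppose that {\rm(1)} and {\rm(2)} hold for $X$ in codimension $n$. Then\\
a) rational and numerical equivalence agree on $CH^n(X)\otimes\Q$, and {\rm(3)} holds for $X$ in codimension $n$;\\
b) $H^i(X,\Q(n))=0$ for $i\ne2n$, and $H^i(X,\sK_n^M)\otimes\Q=0$ for $i\ne n$.
\end{thm}

\begin{proof}
We may suppose $X$ connected, of dimension $d$. Its Frobenius $\phi$ satisfies a rational polynomial equation on cohomology, hence on $h(X)$ by theorem \ref{t:all}. So $h(X)=h_n\oplus h'$, with $\phi-p^n$ nilpotent on $h_n$ and invertible on $h'$. On all the groups in the statement $\phi$ acts by $p^n$ (\cite{So,Ge}, see the proof of \cite[th.~8.17]{K1}). So $h'$ does not contribute to them.

By the Weil conjectures, the realisation of $h_n$ is the generalised eigenspace for $p^n$ in $H^{2n}(\overline X)$. By (1) and (2), this space has a basis of cycle classes $z_1,\dots,z_r$. By hard Lefschetz and (B), the generalised eigenspace for $p^{d-n}$ in $H^{2d-2n}(\overline X)$ is also spanned by cycle classes. Hence there are cycles $z'_j$ with $z_i\cdot z'_j=\delta_{ij}$. The two families split off $\one(-n)[-2n]^{\oplus r}$ from $h_n$. The complement has zero realisation, so it vanishes by theorem \ref{t:all}. Both assertions follow.
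\end{proof}

\begin{thm}\label{t:range}
Assume {\rm(B)}, and let $n,d\ge0$.\\
a) Suppose that, for $0\le c\le n$, {\rm(1)} and {\rm(2)} hold in codimension $n-c$ for all smooth projective varieties of dimension $\le d-c$. Then $(\mathrm K_n)$ is an isomorphism on $\mathcal S_d$.\\
b) The morphisms $(\mathrm K_m)$, $m\le n$, are isomorphisms on $\mathcal S_d$ if and only if {\rm(1)} and {\rm(2)} hold in codimensions $\le n$ for all smooth projective varieties of dimension $\le d$.
\end{thm}

\begin{proof}
Let $C(m)$ be the cone of $(\mathrm K_m)$, and put $C(m)=0$ for $m<0$. Two unconditional facts are established in the first paragraph of the proof of \cite[th.~8.17]{K1}. First, the $\Q$-vector spaces $H^*(X,C(m))$ have transfers and Gysin sequences, in which a smooth subvariety of codimension $c$ contributes through $C(m-c)$. Second, they vanish for a smooth projective $X$ if (1)--(3) hold for $X$ in codimension $m$ and $H^i(X,\sK_m^M)\otimes\Q=0$ for $i<m$.

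Under the hypothesis of a), theorem \ref{t:one} therefore gives $H^*(X,C(n))=0$ for projective $X\in\mathcal S_d$. The hypothesis for $(n,d)$ implies the one for $(n-c,d-c)$. By induction on $d$ and the Gysin sequences, $H^*(X,C(n))$ is unchanged when $X\in\mathcal S_d$ is replaced by a dense open subset. De Jong's alterations and transfers now give its vanishing for all $X\in\mathcal S_d$, as in \cite[th.~5.2]{K1}.

This proves a) and the sufficiency in b). Necessity is \cite[prop.~8.15, cor.~8.16]{K1}, whose proof treats one variety and one weight at a time.
\end{proof}

\begin{cor}\label{c:BT}
Assume {\rm(B)}. Then $(\mathrm K_n)$ is an isomorphism on $\mathcal S_d$ whenever $n\ge d$. If $F$ is a field of transcendence degree $<n$ over $\F_p$, then $K_n^M(F)\otimes\Q=0$.
\end{cor}

\begin{proof}
Statements (1) and (2) are trivial when the codimension is at least the dimension, so theorem \ref{t:range} a) applies. For $n>d$, the target of $(\mathrm K_n)$ vanishes on $\mathcal S_d$ \cite[cor.~6.12]{K1}. This gives the second assertion for finitely generated $F$, hence in general.
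\end{proof}

\begin{cor}\label{c:three}
Assume {\rm(B)}.\\
a) Let $X$ be smooth and projective of dimension $\le3$ over $\F_p$. Then rational and numerical equivalence agree on $X$ with rational coefficients, and $K_i(X)\otimes\Q=0$ for $i>0$.\\
b) Kahn's conjecture holds on $\mathcal S_3$ if and only if the Tate conjecture holds for divisors on surfaces over finite fields of characteristic $p$.
\end{cor}

\begin{proof}
a) We may suppose $X$ connected, and we treat each weight $n$ separately. For $n=0$ and $n\ge\dim X$, use theorem \ref{t:one}. For $n=1$ the assertions are classical, since the units and the numerically trivial line bundles form finite groups. There remains $n=2$ with $\dim X=3$. In the notation of the proof of theorem \ref{t:one}, $L$ and $\Lambda$ induce morphisms between $h_1(-1)[-2]$ and $h_2$ whose realisations are mutually inverse. They are isomorphisms by nilpotence, which reduces weight $2$ to weight $1$.

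b) Necessity is clear. The Tate conjecture for divisors on surfaces implies (1) in codimension $1$ for all varieties \cite{Mo}. By the Hodge index theorem, the Frobenius-invariant form $x\cdot y\cdot L^{\dim X-2}$ is nondegenerate on divisor classes, so (2) follows in codimension $1$. Hard Lefschetz gives (1) and (2) in codimension $\dim X-1$. Now apply theorem \ref{t:range} b).
\end{proof}

\begin{cor}\label{c:equiv}
The conclusions of theorem \ref{t:all} and of corollaries \ref{c:BT} and \ref{c:three} follow from {\rm(1)} alone. They also follow from the equality of homological and numerical equivalence over $\bar\F_p$. Kahn's conjecture is equivalent to the conjunction of {\rm(1)} and {\rm(2)}.
\end{cor}

\begin{proof}
A variety over $\F_q$ is also a variety over $\F_p$, so (1) implies the Tate conjecture over all finite fields of characteristic $p$. The inverse of a hard Lefschetz isomorphism is then a $\Q_l$-linear combination of algebraic correspondences. Some rational combination of the same correspondences is still an isomorphism, and this implies (B) by \cite[th.~2.9]{Kl1}. The equality of homological and numerical equivalence implies (B) by \cite[\S\S4, 5]{Kl2}. The last assertion follows from theorem \ref{t:range} b) and \cite[cor.~8.16]{K1}.
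\end{proof}

\end{document}
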